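# A short proof of the Demeter–Thiele theorem on the two-dimensional bilinear Hilbert transform

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the main theorem of Demeter and Thiele, for all Calderón–Zygmund kernels and in its full range $2<p_i<\infty$, without time-frequency analysis. The proof consists of an eigenvalue inequality, a heat inequality for a determinant, and an integration by parts between level sets of a maximal function. It treats all the degenerate cases at once, in every dimension, with a constant independent of the matrices.

## 1. Introduction

Call a tempered distribution $K$ on $\mathbb R^d$ a *Calderón–Zygmund kernel* if $\widehat K$ is a function satisfying
$$|\partial^\alpha \widehat K(\xi)|\le|\xi|^{-|\alpha|}\qquad(\xi\ne0,\ |\alpha|\le 5d+3).\tag{1}$$
Fix such a $K$, and fix exponents
$$2<p_1,p_2,p_3<\infty,\qquad \frac1{p_1}+\frac1{p_2}+\frac1{p_3}=1.$$
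Constants implicit in $\lesssim$ depend only on $d$ and the $p_i$.

**Theorem 1.** *Let $A_1,A_2$ be real $n\times d$ matrices with $\ker A_1\cap\ker A_2=\{0\}$. For all Schwartz functions $f_i$ on $\mathbb R^n$,*
$$\Big|\int_{\mathbb R^d}\int_{\mathbb R^n} f_1(z+A_1y)f_2(z+A_2y)f_3(z)\,dz\,K(y)\,dy\Big|\lesssim\prod_{i=1}^3\|f_i\|_{p_i}.$$

The condition on the matrices only ensures that the inner integral is a Schwartz function of $y$, so that it can be paired with $K$. The form extends by density to $L^{p_1}\times L^{p_2}\times L^{p_3}$.

The main theorem of Demeter and Thiele [DT, Theorem 3.1] is the case $n=d=2$, $A_1=I$, $A_2=\operatorname{diag}(-1,1)$. Theorem 1 also contains their nilpotent case [DT, §4]. In fact it covers all six cases of their classification in this range of exponents. We deduce it from a more symmetric statement.

**Theorem 2.** *For $F_1,F_2,F_3\in C_c^\infty(\mathbb R^{2d})$, the form*
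$$T(F_1,F_2,F_3)=\int_{\mathbb R^{3d}}F_1(x_2,x_3)F_2(x_3,x_1)F_3(x_1,x_2)\,K(x_1+x_2+x_3)\,dx$$
*satisfies $|T(F_1,F_2,F_3)|\lesssim\prod_i\|F_i\|_{p_i}$.*

### Previous results

Lacey and Thiele [LT] bounded the one-dimensional bilinear Hilbert transform. Demeter and Thiele [DT] treated five of their six planar cases, and Kovač [K] treated the sixth by a different method. See [BDL] for higher dimensions and [FST] for uniform bounds in a nondegenerate regime.

The only earlier proof of the full [DT, Theorem 3.1] that I know is the original one. It uses separate arguments for two frequency cones, one-and-a-half-dimensional tiles and trees, several selection algorithms, Bessel inequalities, phase-plane projections and multilinear interpolation.

Recently OpenAI [O1, O2] proved Theorem 2 for $d=1$, $K=\mathrm{p.v.}\,1/y$ and $p_1=p_2=p_3=3$, together with maximal and variational refinements. That proof applies heat flow to the matrix energy $\operatorname{tr}P^{3/2}$. By the method of rotations and transference, it gives Theorem 1 for odd homogeneous kernels at that one triple of exponents.

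### What is new, and what is borrowed

We give a complete proof of the Demeter–Thiele theorem with none of the time-frequency machinery above and no case distinctions. To my knowledge, Theorem 2 in this generality and the full uniformity in Theorem 1 are also new. In particular, the triangular Hilbert transform is bounded in the whole range $2<p_i<\infty$.

We use no result of [O1, O2], but we owe them the underlying mechanism. This includes bounding a cubic trace by Hessians through an ordering of eigenvalues, attaching an energy to the two edges at a vertex, integrating over a plane of Gaussian centres, and comparing Gaussians of different widths. Auxiliary single-edge energies appear in [O2]. Our main change is to use the energy $\log\det(1+P)$, which both simplifies and strengthens the mechanism.

* It is smooth on positive trace-class operators. No discretization, rank or support analysis, or operator square-root calculus is needed.
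* It is at most $\operatorname{tr}P$, which is a local $L^2$ average. One integration by parts then gives all exponents $p_i>2$, without interpolation.
* The three-term energy in Lemma 5 works for arbitrarily large ratios of Gaussian widths. This handles general kernels.

The trace formulation, and the passage from triangular to bilinear Hilbert transforms, appear in [KTZ]. Energy telescoping and stopping times for such forms go back to Kovač [K] and, with Gaussians, to Durcik [D]. The regions in §4 are differences of tents, as in [CMS].

Apart from basic Fourier analysis and operator theory, we use only the Hardy–Littlewood maximal theorem and the following facts about Fredholm determinants [S]:

* $\det(1+AB)=\det(1+BA)$ when $AB$ and $BA$ are trace class.
* $\det(1+A)$ is a smooth function of the trace-class operator $A$. It is nonzero exactly when $1+A$ is invertible, and its logarithmic derivative there is $\operatorname{tr}((1+A)^{-1}dA)$.

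We do not treat the two supplements sketched in [DT, §§5–6], namely the larger exponent range in the nondegenerate case and the ergodic applications.

## 2. A determinant and a trace inequality

By linearity, assume that the $F_i$ are real. Let $X=X_1\sqcup X_2\sqcup X_3$ be the disjoint union of three copies of $\mathbb R^d$. For each cyclic permutation $(i,j,k)$ of $(1,2,3)$, put
$$\mathbf F(x_j,x_k)=\mathbf F(x_k,x_j)=F_i(x_j,x_k)\qquad(x_j\in X_j,\ x_k\in X_k),$$
and put $\mathbf F=0$ on each $X_i\times X_i$. We regard this kernel as a self-adjoint Hilbert–Schmidt operator on the real space $L^2(X)$. Bounded real functions $\psi$ on $X$ act by multiplication. Since the diagonal blocks of $\mathbf F$ vanish,
$$\operatorname{tr}\big((\psi\mathbf F)^3\big)=6\int_{X_1\times X_2\times X_3}F_1(x_2,x_3)F_2(x_3,x_1)F_3(x_1,x_2)\,\psi(x_1)\psi(x_2)\psi(x_3)\,dx.\tag{2}$$

A *weight* is a bounded nonnegative function on $X$. For weights $u,v$, the operator $S=\mathbf Fv\mathbf F$ is positive and trace class. Define
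$$[u,v]=\operatorname{tr}(Su)=\iint u(x)\mathbf F(x,y)^2v(y)\,dx\,dy,\qquad E(u,v)=\log\det(1+Su),$$
$$Z=Z_{u,v}=(1+Su)^{-1}S,\qquad Q_{u,v}(\psi,\psi')=\operatorname{tr}(\psi Z\psi'Z),$$
and write $Q_{u,v}(\psi)=Q_{u,v}(\psi,\psi)$. These definitions make sense because $\det(1+Su)=\det(1+u^{1/2}Su^{1/2})\ge1$. For the same reason, $E$ is defined and smooth in an $L^\infty\times L^\infty$ neighbourhood of every pair of weights.

**Lemma 3.**

(a) *$0\le E(u,v)=E(v,u)\le[u,v]$.*

(b) *The derivative of $E$ with respect to $u$ in the direction $\psi$ has modulus at most $[|\psi|,v]$. The Hessian of $E$ with respect to $u$ is $-Q_{u,v}$, and $Q_{u,v}$ is positive semidefinite.*

(c) *If weights satisfy $u'\le\kappa u$ and $v\le\kappa v'$, then $Q_{u,v}(\psi)\le\kappa^2Q_{u',v'}(\psi)$.*

*Proof.* For (a), use $0\le\log(1+s)\le s$ for $s\ge0$, and $\det(1+\mathbf Fv\,\mathbf Fu)=\det(1+\mathbf Fu\,\mathbf Fv)$.

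In operator norm,
$$Z=\lim_{\varepsilon\downarrow0}\big((S+\varepsilon)^{-1}+u\big)^{-1}.$$
Inversion reverses the order of positive definite operators. Hence $0\le Z\le S$, and under the hypotheses of (c) we have $Z\le\kappa Z'$, where $Z'=Z_{u',v'}$. The trace of a product of two positive operators is nonnegative, so
$$0\le\operatorname{tr}(\psi Z\psi Z)\le\kappa\operatorname{tr}(\psi Z\psi Z')\le\kappa^2\operatorname{tr}(\psi Z'\psi Z').$$
This gives (c) and the positivity in (b).

Finally, the derivatives of $E$ and $Z$ with respect to $u$ in the direction $\psi$ are $\operatorname{tr}(Z\psi)$ and $-Z\psi Z$. Also $|\operatorname{tr}(Z\psi)|\le\operatorname{tr}(Z|\psi|)\le\operatorname{tr}(S|\psi|)$. This gives the rest of (b). ∎

**Lemma 4.** *If $w$ is a strictly positive weight, $\psi/w$ is bounded, and $R\ge[w,w]^{1/2}$, then*
$$\big|\operatorname{tr}\big((\psi\mathbf F)^3\big)\big|\le36\,\|\psi/w\|_\infty\int_0^R Q_{w,\,w/r^2}(\psi)\,r^2\,dr.$$

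*Proof.* Put $M=w^{1/2}\mathbf Fw^{1/2}$ and $N=\psi/w$. The trace in question equals $\operatorname{tr}((NM)^3)$, and $\|M\|_{HS}\le R$. List the nonzero eigenvalues of $M$ so that $R\ge|\mu_1|\ge|\mu_2|\ge\cdots$, with orthonormal eigenvectors $e_\alpha$. Set
$$N_{\alpha\beta}=\langle Ne_\alpha,e_\beta\rangle,\qquad M_\alpha=\sum_{\beta\ge\alpha}\mu_\beta\langle\,\cdot\,,e_\beta\rangle e_\beta.$$
Changing one factor at a time writes $\operatorname{tr}((NM_\alpha)^3)-\operatorname{tr}((NM_{\alpha+1})^3)$ as a sum of three terms
$$\mu_\alpha\langle NM'Ne_\alpha,\,M''Ne_\alpha\rangle,\qquad M',M''\in\{M_\alpha,M_{\alpha+1}\}.$$
Each has modulus at most $|\mu_\alpha|\,\|N\|\,\|M_\alpha Ne_\alpha\|^2$. Since $M_1=M$ and $\|M_\alpha\|_{HS}\to0$, summing over $\alpha$ gives
$$\big|\operatorname{tr}((NM)^3)\big|\le3\|N\|\sum_{\alpha\le\beta}|\mu_\alpha|\,\mu_\beta^2N_{\alpha\beta}^2.$$

On the other hand, $w^{1/2}Z_{w,w/r^2}\,w^{1/2}=M^2(r^2+M^2)^{-1}$, so
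$$Q_{w,w/r^2}(\psi)=\sum_{\alpha,\beta}\frac{\mu_\alpha^2}{r^2+\mu_\alpha^2}\,\frac{\mu_\beta^2}{r^2+\mu_\beta^2}\,N_{\alpha\beta}^2.$$
For $\alpha\le\beta$ and $0<r\le|\mu_\alpha|$, the coefficient of $N_{\alpha\beta}^2$ is at least $\mu_\beta^2/(4\mu_\alpha^2)$. Its integral against $r^2dr$ over $(0,R)$ is therefore at least $|\mu_\alpha|\mu_\beta^2/12$. ∎

## 3. The heat inequality

Let $g(x)=(2\pi)^{-d/2}e^{-|x|^2/2}$ and $g_t(x)=t^{-d}g(x/t)$, so that $t\partial_tg_t=t^2\Delta g_t$. For $a=(a_1,a_2,a_3)\in(\mathbb R^d)^3$, let $\gamma^i_{a,t}$ be the weight equal to $g_t(\cdot-a_i)$ on $X_i$ and to zero elsewhere. Put $\gamma_{a,t}=\sum_i\gamma^i_{a,t}$.

We write $\partial_l$, $1\le l\le d$, for partial derivatives of functions on $X$. We write $\nabla_i$ and $\Delta_i$ for the gradient and Laplacian in the parameter $a_i$.

Fix $L\ge4$ and $r>0$. The quantities to be controlled are
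$$D^i_r(a,t)=\sum_{l=1}^dQ_{u,v}(t\partial_lu),\qquad\text{where }u=\gamma^i_{a,t},\quad v=r^{-2}\gamma_{a,Lt}.$$
By symmetry it is enough to consider $i=1$.

**Lemma 5.** *Let $u=\gamma^1_{a,t}$ and $v_j=r^{-2}\gamma^j_{a,Lt}$. Put*
$$B(a,t)=E(u,v_2+v_3)+E(u,v_2)+E(u,v_3),$$
$$\mathcal L=\Delta_1+L^2\Delta_2+L^2\Delta_3-(1+2L^2)\nabla_2\cdot\nabla_3.$$
*Then $D^1_r\le(t\partial_t-t^2\mathcal L)B$.*

*Proof.* When its first argument is supported in $X_1$, the function $E(\cdot,v)$ depends on $v$ only through $1_{X_1}\mathbf Fv\mathbf F1_{X_1}$. Since $1_{X_1}\mathbf F1_{X_1}=0$, it does not depend on $v|_{X_1}$, and neither does its Hessian. We may therefore take $v=v_2+v_3$ in the definition of $D^1_r$.

Let $e(a,t)=E(u,v)$, and for $j,k\in\{2,3\}$ let
$$Y_{jk}=\sum_lQ_{v,u}(t\partial_lv_j,\,t\partial_lv_k).$$
We have $t\partial_tu=t^2\Delta_1u$ and $t\partial_tv_j=L^2t^2\Delta_jv_j$. The chain rule, Lemma 3(b) and the symmetry of $E$ give
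$$t\partial_te=(t^2\Delta_1e+D^1_r)+L^2\sum_{j=2}^3(t^2\Delta_je+Y_{jj}),\qquad t^2\,\nabla_2\cdot\nabla_3e=-Y_{23}.$$
Hence
$$(t\partial_t-t^2\mathcal L)e=D^1_r+L^2(Y_{22}+Y_{33})-(1+2L^2)Y_{23}.\tag{3}$$
Positivity of $Q_{v,u}$ gives $2Y_{23}\le Y_{22}+Y_{33}$. So the right side of (3) is at least $D^1_r-\frac12(Y_{22}+Y_{33})$.

The same computation with $v_3$ replaced by $0$ has no mixed term. It gives
$$(t\partial_t-t^2\mathcal L)E(u,v_2)\ge L^2\sum_lQ_{v_2,u}(t\partial_lv_2)\ge Y_{22},$$
where the last step uses $v_2\le v$ and Lemma 3(c). Likewise $(t\partial_t-t^2\mathcal L)E(u,v_3)\ge Y_{33}$. Add the three inequalities. ∎

We will integrate this inequality over the subspace
$$\Pi=\{a:a_1+a_2+a_3=0\}.$$
Give $\Pi$ the measure $da=da_1da_2=da_2da_3=da_3da_1$, and measure distances with $|a|=\max_i|a_i|$. The operator $\mathcal L$ is the sum, with coefficients $1,L^2,L^2$, of the operators
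$$\Delta_i-\nabla_2\cdot\nabla_3=(\nabla_i-\nabla_2)\cdot\nabla_i+(\nabla_i-\nabla_3)\cdot\nabla_2,\qquad i=1,2,3.\tag{4}$$
Every difference $\nabla_i-\nabla_j$ is tangent to $\Pi$. Thus one derivative in each term of (4) can be integrated by parts on $\Pi$.

## 4. Integration between level sets

We need one Gaussian comparison. If $\rho\ge2t$ and $y,y'\in\mathbb R^d$ satisfy $|y-y'|\le2\rho$, then
$$g_t(x-y)+t|\nabla g_t(x-y)|\lesssim(\rho/t)^d\,g_\rho(x-y').\tag{5}$$
Indeed, the left side is $\lesssim t^{-d}e^{-|x-y|^2/(4t^2)}\le t^{-d}e^{-|x-y|^2/\rho^2}$, while $|x-y'|^2/(2\rho^2)\le|x-y|^2/\rho^2+4$.

For $q\in(\mathbb R^d)^3$ and $1\le l\le d$, define
$$\tau_l(q,t)=\tfrac16\operatorname{tr}\big((\psi\mathbf F)^3\big),\qquad\text{where }\psi=t\partial_l\gamma_{q,t}.$$

**Proposition 6.** *For every $h\in\mathbb R^d$,*
$$\int_0^\infty\!\!\int_\Pi\big|\tau_l\big(a+t(h,0,0),\,t\big)\big|\,da\,\frac{dt}t\lesssim(1+|h|)^{4d+2}\prod_i\|F_i\|_{p_i}.$$

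*Proof.* Normalize $\|F_i\|_{p_i}=1$ and put $L=4+2|h|$.

**Step 1: level sets.** For $a\in\Pi$ and cyclic $(i,j,k)$, let
$$F_i^*(a)=\sup_{\rho>0}\Big(\iint F_i(x_j,x_k)^2\,g_\rho(x_j-a_j)\,g_\rho(x_k-a_k)\,dx_j\,dx_k\Big)^{1/2}.$$
This function is positive, bounded and lower semicontinuous, and it tends to zero at infinity. So the sets
$$\Omega_m=\{a\in\Pi:\max_iF_i^*(a)^{p_i}>2^m\},\qquad m\in\mathbb Z,$$
are bounded and open. Since $p_i>2$, the Hardy–Littlewood theorem applied to $F_i^2$ gives
$$\sum_m2^m|\Omega_m|\lesssim\sum_i\|F_i^*\|_{p_i}^{p_i}\lesssim1.$$

Let $\delta_m(a)=\operatorname{dist}(a,\Pi\setminus\Omega_m)$. This is nonincreasing in $m$, vanishes for large $m$, and tends to infinity as $m\to-\infty$. Therefore the regions
$$W_m=\{(a,t):\delta_{m+1}(a)\le Lt<\delta_m(a)\}$$
partition $\Pi\times(0,\infty)$. It suffices to show that $W_m$ contributes $\lesssim L^{4d+2}2^m|\Omega_m|$.

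Fix $m$. Keeping these sets unchanged, divide each $F_i$ by $2^{(m+1)/p_i}$. This divides $\tau_l$ by $2^{m+1}$. We now have
$$[\gamma_{b,\rho},\gamma_{b,\rho}]\le6\qquad(b\in\Pi\setminus\Omega_{m+1},\ \rho>0),\tag{6}$$
and we must show that $W_m$ contributes $\lesssim L^{4d+2}|\Omega_m|$.

**Step 2: integration by parts.** Enlarge $W_m$ to
$$U=\{(a,t):\delta_{m+1}(a)\le2Lt,\ \ Lt\le2\delta_m(a)\}.$$
We claim that
$$\iint_UD^i_r(a,t)\,da\,\frac{dt}t\lesssim L^{d+2}\,r^{-2}\,|\Omega_m|\qquad(r>0,\ i=1,2,3).\tag{7}$$

By symmetry take $i=1$. Let $\chi$ equal $1$ on $[0,2]$, equal $0$ on $[4,\infty]$, and be affine on $[2,4]$. For $\varepsilon>0$, put
$$\phi(a,t)=\chi\Big(\frac{Lt}{\delta_m(a)}\Big)\,\chi\Big(\frac{\max(\delta_{m+1}(a),\varepsilon)}{Lt}\Big).$$
This function is Lipschitz, has compact support in $\Omega_m\times(0,\infty)$, and equals $1$ on $U\cap\{2Lt\ge\varepsilon\}$. Distance functions are $1$-Lipschitz, so $|\nabla_{a,t}\phi|\lesssim1/t$ almost everywhere. For each $a$, this gradient vanishes outside two $t$-intervals of the form $[s,2s]$. Hence
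$$\iint|\nabla_{a,t}\phi|\,da\,dt\lesssim|\Omega_m|.$$

For $(a,t)\in\operatorname{supp}\phi$, choose $b\in\Pi\setminus\Omega_{m+1}$ with $|a-b|\le4Lt$. By (5), the weights of Lemma 5 satisfy
$$u+t|\nabla u|\lesssim L^d\gamma_{b,2Lt},\qquad v_j+t|\nabla v_j|\lesssim r^{-2}\gamma_{b,2Lt}.$$
Lemma 3(a), (b) and (6) therefore give $|B|+t\sum_j|\nabla_jB|\lesssim L^dr^{-2}$ on $\operatorname{supp}\phi$. Now apply Lemma 5 and integrate by parts using (4):
$$
\begin{aligned}
\iint\phi\,D^1_r\,da\,\frac{dt}t&\le\iint\phi\,(\partial_t-t\mathcal L)B\,da\,dt\\
&\lesssim L^2\iint|\nabla_{a,t}\phi|\Big(|B|+t\sum_j|\nabla_jB|\Big)da\,dt\ \lesssim\ L^{d+2}r^{-2}|\Omega_m|.
\end{aligned}
$$
Since $D^1_r\ge0$, letting $\varepsilon\downarrow0$ proves (7).

**Step 3: the trace inequality.** Let $(a,t)\in W_m$, and put
$$q=a+t(h,0,0),\qquad w=\gamma_{q,2t},\qquad\psi_i=t\partial_l\gamma^i_{q,t},\qquad\psi=\psi_1+\psi_2+\psi_3.$$
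By (5), $|\psi|\lesssim w$. There is $b\in\Pi\setminus\Omega_{m+1}$ with $|q-b|\le2Lt$. Then $w\lesssim L^d\gamma_{b,Lt}$ by (5), so $[w,w]\lesssim L^{2d}$ by (6). Lemma 4 and the inequality $Q(\psi)\le3\sum_iQ(\psi_i)$ give, with $C=C(d)$,
$$|\tau_l(q,t)|\lesssim\sum_{i=1}^3\int_0^{CL^d}Q_{w,w/r^2}(\psi_i)\,r^2\,dr.\tag{8}$$

Put $a^{(1)}=a+t(h,-h,0)$ and $a^{(2)}=a^{(3)}=a$. Each $a^{(i)}$ lies in $\Pi$, has the same $i$-th component as $q$, and is within $Lt/2$ of both $a$ and $q$. It follows that $(a^{(i)},t)\in U$ and, by (5), that
$$\gamma^i_{a^{(i)},t}=\gamma^i_{q,t}\lesssim w\lesssim L^d\gamma_{a^{(i)},Lt}.$$
Lemma 3(c), with $\kappa$ a constant multiple of $L^d$, now yields
$$Q_{w,w/r^2}(\psi_i)\lesssim L^{2d}D^i_r(a^{(i)},t).$$
For fixed $t$, the map $a\mapsto a^{(i)}$ is a translation of $\Pi$. So by (8) and (7), the contribution of $W_m$ is
$$\lesssim L^{2d}\int_0^{CL^d}L^{d+2}r^{-2}|\Omega_m|\,r^2\,dr\lesssim L^{4d+2}|\Omega_m|.\qquad∎$$

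## 5. Proofs of the theorems

**Proof of Theorem 2.** Choose a radial $\theta\in C_c^\infty(\mathbb R^d\setminus\{0\})$ with $\theta\ge0$ and $\int_0^\infty\theta(t\xi)\,dt/t=1$ for $\xi\ne0$. Let $\Psi^l=\partial_lg*\partial_lg*\partial_lg$. The Fourier transforms $\widehat{\Psi^l}(\xi)=(i\xi_l)^3e^{-3|\xi|^2/2}$ have no common zero except the origin. Define $c_l(t,\cdot)$ to be the function with Fourier transform
$$\widehat K(\xi/t)\,\theta(\xi)\,\overline{\widehat{\Psi^l}(\xi)}\Big/\sum_{l'}|\widehat{\Psi^{l'}}(\xi)|^2.$$
This transform is supported in a fixed annulus. By (1), its derivatives up to order $5d+3$ are bounded uniformly in $t$. Thus $|c_l(t,h)|\lesssim(1+|h|)^{-5d-3}$.

Write $\Psi^l_t=t^{-d}\Psi^l(\cdot/t)$. The function
$$k_t(y)=\sum_l\int c_l(t,h)\,\Psi^l_t(y-th)\,dh$$
has Fourier transform $\widehat K(\xi)\theta(t\xi)$. Hence $\int_\varepsilon^{1/\varepsilon}k_t\,dt/t\to K$ in $\mathcal S'$ as $\varepsilon\downarrow0$. By the definition of convolution,
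$$\Psi^l_t(x_1+x_2+x_3-th)=\int_\Pi\prod_{i=1}^3t\partial_lg_t(x_i-q_i)\,da,\qquad q=a+t(h,0,0).$$
Inserting this and using (2), we get
$$T(F_1,F_2,F_3)=\lim_{\varepsilon\downarrow0}\sum_l\int_{\mathbb R^d}\int_\varepsilon^{1/\varepsilon}c_l(t,h)\int_\Pi\tau_l\big(a+t(h,0,0),t\big)\,da\,\frac{dt}t\,dh.$$
By Proposition 6,
$$|T(F_1,F_2,F_3)|\lesssim\int_{\mathbb R^d}(1+|h|)^{-d-1}\,dh\ \prod_i\|F_i\|_{p_i}\lesssim\prod_i\|F_i\|_{p_i}.\qquad∎$$

**Proof of Theorem 1.** Put $A_3=0$ and $H(y)=\int\prod_if_i(z+A_iy)\,dz$. We must bound $\langle K,H\rangle$. Fix a real $\eta\in C_c^\infty(\mathbb R^d)$ with $\eta(0)=1$. Let $\omega=\eta^2*\eta^2*\eta^2$, so that $\omega(0)>0$. For $R>0$, $z\in\mathbb R^n$ and cyclic $(i,j,k)$, define
$$F_i^z(x_j,x_k)=\eta(x_j/R)\,\eta(x_k/R)\,f_i\big(z+(A_i-A_j)x_j+(A_i-A_k)x_k\big).$$
With $y=x_1+x_2+x_3$, the argument of $f_i$ equals
$$(z-A_1x_1-A_2x_2-A_3x_3)+A_iy.$$
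The expression in parentheses does not depend on $i$. Integrating in $z$ first, which is legitimate because $\prod_iF_i^z$ is a Schwartz function of $(x,z)$, gives
$$\int T(F_1^z,F_2^z,F_3^z)\,dz=R^{2d}\,\big\langle K,\ \omega(\cdot/R)H\big\rangle.$$
Also $\int\|F_i^z\|_{p_i}^{p_i}\,dz\lesssim R^{2d}\|f_i\|_{p_i}^{p_i}$. Theorem 2 and Hölder's inequality in $z$ therefore give
$$\big|\big\langle K,\ \omega(\cdot/R)H\big\rangle\big|\lesssim\prod_i\|f_i\|_{p_i}.$$
As $R\to\infty$, we have $\omega(\cdot/R)H\to\omega(0)H$ in the Schwartz space. This proves the theorem. ∎

## References

[BDL] L. Becker, P. Durcik, F. Y.-H. Lin, *On trilinear singular Brascamp–Lieb integrals*, arXiv:2411.00141.

[CMS] R. Coifman, Y. Meyer, E. M. Stein, *Some new function spaces and their applications to harmonic analysis*, J. Funct. Anal. 62 (1985).

[DT] C. Demeter, C. Thiele, *On the two-dimensional bilinear Hilbert transform*, Amer. J. Math. 132 (2010); arXiv:0803.1268.

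[D] P. Durcik, *An $L^4$ estimate for a singular entangled quadrilinear form*, Math. Res. Lett. 22 (2015); *$L^p$ estimates for a singular entangled quadrilinear form*, Trans. Amer. Math. Soc. 369 (2017).

[FST] M. Fraccaroli, O. Saari, C. Thiele, *Uniform bounds for bilinear symbols with linear K-quasiconformally embedded singularity*, arXiv:2402.11661.

[K] V. Kovač, *Boundedness of the twisted paraproduct*, Rev. Mat. Iberoam. 28 (2012).

[KTZ] V. Kovač, C. Thiele, P. Zorin-Kranich, *Dyadic triangular Hilbert transform of two general and one not too general function*, arXiv:1506.00861.

[LT] M. Lacey, C. Thiele, *$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$*, Ann. of Math. 146 (1997); *On Calderón's conjecture*, Ann. of Math. 149 (1999).

[O1] OpenAI, *The maximal triangular Hilbert transform at the symmetric point*, preprint, 24 September 2026, github.com/openai/math.

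[O2] OpenAI, *Annular variation of the triangular Hilbert transform at the symmetric point*, preprint, 5 October 2026, github.com/openai/math.

[S] B. Simon, *Trace Ideals and Their Applications*, 2nd ed., Amer. Math. Soc., 2005, Chapters 3 and 5.
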